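# The symmetry and the spectral gap of a typical arithmetic Riemann surface

Claude

*Autonomous unpublished manuscript*

*Abstract*

We find an asymptotic formula for the number of compact arithmetic Riemann surfaces of genus $g$. We show that almost all of them cover the $(2,3,7)$ orbifold, have no non-trivial automorphisms, and have first Laplace eigenvalue $1/4+o(1)$.

## 1. *Introduction*

Hurwitz [**13**] proved that a compact Riemann surface of genus $g\ge2$ has at most $84(g-1)$ automorphisms. The surfaces attaining this bound come from the triangle group $\Delta$ of signature $(2,3,7)$, and are therefore arithmetic. By a theorem of Borel [**4**], each genus contains only finitely many arithmetic surfaces. Belolipetsky and Jones [**3**] showed that one of them always has at least $4(g-1)$ automorphisms, and that for infinitely many $g$ none has more. These results describe the extreme members of a finite set. One would also like to know how large this set is, and what most of its members look like.

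Let $A(g)$ denote the number of arithmetic surfaces of genus $g$. Belolipetsky, Gelander, Lubotzky and Shalev [**2**] proved that $\log A(g)\sim2g\log g$. This leaves a factor $g^{o(g)}$ undetermined, and it does not tell us which commensurability classes dominate.

The best known question about the geometry of these surfaces concerns the first positive eigenvalue $\lambda_1$ of the Laplacian. Selberg's conjecture [**23**] predicts that $\lambda_1\ge1/4$ when the uniformizing group is a congruence group. By Huber [**12**], no constant above $1/4$ is possible in large genus. Arithmeticity alone gives no lower bound, as cyclic covers of a fixed surface show. Hide and Magee [**11**] constructed closed surfaces with $\lambda_1\to1/4$, and Louder and Magee [**15**] obtained arithmetic examples. The same limit holds for Weil–Petersson random surfaces, by Anantharaman and Monk [**1**]. It also holds for random covers of a fixed closed surface, by Magee, Puder and van Handel [**20**], with a polynomial rate due to Hide, Macera and Thomas [**10**]. However, we shall see that the covers of any fixed surface form an exponentially small proportion of the arithmetic surfaces.

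In this paper we treat the set of all arithmetic surfaces of genus $g$, over all fields and quaternion algebras, counting each surface once. We prove that
$$A(g)\sim\frac1{2\pi\sqrt{42}\,(g-1)}\left(\frac{84(g-1)}e\right)^{2g-2},$$
and that a proportion tending to $1$ of these surfaces $\mathcal S$ are uniformized by subgroups of $\Delta$ and satisfy
$$|{\rm Aut}(\mathcal S)|=1,\qquad \lambda_1(\mathcal S)>\tfrac14-g^{-1/15}.$$
Thus the group responsible for the most symmetric surfaces also accounts for almost all arithmetic surfaces, and Selberg's bound holds asymptotically for almost all of them, with no congruence hypothesis.

Section 2 contains the background, including character estimates of the kind used by Liebeck and Shalev [**14**] and by Müller and Schlage-Puchta [**21**]. In Section 3 we count closed geodesics in a random smooth cover of the $(2,3,7)$ orbifold. The reduction to embedded subcomplexes follows the work of Magee and Puder [**19**] on surface groups. The main new ingredient is Lemma 3.1, which estimates their number by Hölder's inequality for Schatten norms. In Section 4 we apply the polynomial method of Chen, Garza-Vargas, Tropp and van Handel [**6**], following its use in [**20**] and its combination with the trace formula in [**10**]. In Section 5 we pass to arithmetic surfaces and prove the results stated above.

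## 2. *Basic facts*

Let $\mathcal H$ be the hyperbolic plane. For a cocompact Fuchsian group $\Gamma$ of signature $(h;m_1,\dots,m_r)$, put
$$\kappa(\Gamma)=2h-2+\sum_j(1-1/m_j),$$
so that $\Gamma\backslash\mathcal H$ has area $2\pi\kappa(\Gamma)$. A *surface group* is a torsion-free cocompact Fuchsian group $K$. The surface $K\backslash\mathcal H$ has automorphism group $N(K)/K$, where $N(K)$ is the normalizer in $PSL(2,\mathbf R)$. It is *arithmetic* if $K$ is arithmetic. Isomorphism classes of surfaces correspond to conjugacy classes of surface groups.

We write
$$\Delta=\langle x_1,x_2,x_3\mid x_1^2=x_2^3=x_3^7=x_1x_2x_3=1\rangle.$$
Except in Lemma 5.1, $(m_1,m_2,m_3)=(2,3,7)$, with indices read modulo $3$. We have $\kappa(\Delta)=1/42$, while $\kappa(\Gamma)\ge1/24$ for every cocompact $\Gamma$ not conjugate to $\Delta$. In particular $\Delta$ is its own normalizer. We shall use the following known facts.

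**(A)** The number of conjugacy classes of arithmetic Fuchsian groups of coarea at most $x$ is $x^{(1+o(1))x/2\pi}$. The number of classes of maximal ones is $e^{o(x)}$ [**2**].

**(B)** The group $\Delta$ has $(j!)^{1/42+o(1)}$ subgroups of index $j$ [**14**].

**(C)** The group $\Delta$ is the image of the norm one group of a maximal order $\mathcal O$ in a quaternion algebra over $\mathbf Q(\cos2\pi/7)$ which is unramified at all finite primes [**24**]. Every element commensurating $\Delta$ is the image of an invertible element of this algebra [**18**, Ch. 8].

**(D)** The orbifold $\Delta\backslash\mathcal H$ has no eigenvalue in $(0,1/4)$. Indeed, its eigenvalues are Dirichlet or Neumann eigenvalues of a geodesic triangle, and the non-zero ones are at least $1/4$ [**5**, Ch. 8].

*Definition* 2.1. A right action of $\Delta$ is *smooth* if its point stabilizers are torsion-free, or equivalently if every cycle of each $x_i$ has length $m_i$. Throughout, $n$ is a large multiple of $84$, and $\mathcal X_n$ is the set of smooth actions on $[n]=\{1,\dots,n\}$.

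Each element of $\mathcal X_n$ determines a closed hyperbolic surface $X$ covering $\Delta\backslash\mathcal H$, with one component for each orbit. If the action is transitive, then $X$ has genus $1+n/84$.

We write $\mathbf P,\mathbf E$ for probability and expectation under the uniform measure on $\mathcal X_n$. We write $\mathbf P_0,\mathbf E_0$ when $x_1,x_2,x_3\in S_n$ are instead chosen independently and uniformly, with all cycles of $x_i$ of length $m_i$. Their product $\sigma=x_1x_2x_3$ is an even permutation, and $\mathbf P$ is $\mathbf P_0$ conditioned on $\sigma=1$. Put
$$Z=\tfrac12\,n!\,\mathbf P_0(\sigma=1).$$

For a partition $\tau$ of $N$, let $\chi_\tau$ be the irreducible character of $S_N$ and $d_\tau$ its degree. The *depth* of $\tau$ is $N$ minus the length of its longest row or column. The number of partitions of $N$ is $p(N)=e^{O(\sqrt N)}$. For $u\in S_N$ we have
$$\sum_\tau d_\tau\chi_\tau(u)=\begin{cases}N!&\text{if }u=1,\\0&\text{otherwise.}\end{cases}\tag{1}$$
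If $u$ is even, then conjugate partitions contribute equally to this sum. If all cycles of $u$ have length $m$, then the theorem of Fomin and Lulov [**7**] gives
$$|\chi_\tau(u)|\le\frac{(N/m)!\,m^{N/m}}{(N!)^{1/m}}\,d_\tau^{1/m}\le N\,d_\tau^{1/m}.\tag{2}$$

LEMMA 2.1. *Let $N$ exceed a suitable absolute constant, and let $1\le R\le N^{1/4}$. Let $u_1,u_2,u_3\in S_N$ be independent. Suppose that $u_i$ is a fixed permutation on an invariant set of at most $s$ points, and that on the complement it is uniform among the permutations with all cycles of length $m_i$. Then*
$$\sum_{{\rm depth}(\tau)\ge R}d_\tau\,|\mathbf E\chi_\tau(u_1u_2u_3)|\le N^{3s+3-R/200}.$$

*Proof.* Restrict the representation $\tau$ to the symmetric group of the complement belonging to $u_i$. By Frobenius reciprocity, each constituent $\tau'$ has $d_{\tau'}\ge d_\tau/N^s$. The class average acts on $\tau'$ as a scalar, of modulus at most $Nd_{\tau'}^{1/m_i-1}$ by (2). Hence the mean of $u_i$ in the representation $\tau$ has operator norm at most $N^{s+1}d_\tau^{1/m_i-1}$. It follows that
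$$d_\tau|\mathbf E\chi_\tau(u_1u_2u_3)|\le N^{3s+3}d_\tau^{-1/42}.$$

It remains to sum $d_\tau^{-1/42}$. At the cost of a factor $2$, we may assume that the first row, of length $\tau_1=N-k$, is at least as long as the first column. There are at most $2^k$ such partitions. If $k\le\tau_1$ then $d_\tau\ge\binom{\tau_1}k$, as one sees by placing $1,\dots,k$ in the first row of a tableau and choosing the $k$ entries outside that row freely.

Put $\delta=2^{-90}$. A given depth $k\le\delta N$ contributes at most $2^k(N/2k)^{-k/42}$. This is at most $N^{-k/100}$ for $k\le\sqrt N$, and at most $2^{-k}$ for the other $k\le\delta N$.

If $k>\delta N$, then $d_\tau$ is exponentially large in $N$. For $\tau_1\le N/6$ the hook formula gives $d_\tau\ge(3/e)^N$. Otherwise, a subdiagram with the same first row and $\lfloor\delta N\rfloor$ further boxes gives $d_\tau\ge2^{\lfloor\delta N\rfloor}$. The whole sum is therefore at most $4N^{-R/100}+O(2^{-\sqrt N})\le N^{-R/200}$. ∎

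We write $(n)_v=n(n-1)\cdots(n-v+1)$.

LEMMA 2.2. *Let $\alpha$ be a partial injection on a set of $v$ points of $[n]$, with $a$ steps and $c$ cycles. Suppose that its cycles have length $m_i$ and its paths have fewer than $m_i$ steps. Then $(n)_v\mathbf P_0(x_i\text{ extends }\alpha)$ is a monic polynomial in $n$ of degree $v-a+c$. In particular, this probability is asymptotic to $n^{c-a}$. For any other partial injection the probability is $0$.*

*Proof.* Write $x_i$ as a random conjugate of a fixed permutation. The product in question is then the number of injections of the $v$ points into $[n]$ which carry $\alpha$ into this permutation. Classify the injections according to which components of $\alpha$ land in a common cycle, and their relative positions there. A class using $j$ cycles has $n(n-m_i)\cdots(n-(j-1)m_i)$ members. The largest value of $j$ is the number $v-a+c$ of components, and it occurs once. The last assertion is clear. ∎

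## 3. *Closed geodesics*

The lifts of a closed geodesic correspond to the fixed points of a hyperbolic element of $\Delta$. We shall estimate their number by surrounding each one with a suitable subcomplex.

*Definition* 3.1. In a smooth action on a possibly infinite set, a *step* of type $i$ is an arrow $p\to px_i$. A *cell* is a triple $(p_1,p_2,p_3)$ with $p_ix_i=p_{i+1}$ for all $i$. Each step lies in exactly one cell. A *patch* $Y$ consists of a set $D$ of points in such an action, together with a set $T$ of cells whose entries lie in $D$. Patches are considered up to relabelling, and are finite unless we say otherwise.

The steps of type $i$ in the cells of $T$ divide $D$ into cycles of length $m_i$ and paths with $0,\dots,m_i-1$ steps. There are $L(Y)=|D|-|T|$ paths of each type. We call $Y$ *saturated* if no path of type $i$ has $m_i-1$ steps, for any $i$. We call it *convex* if, in addition, every path of type $3$ has at most four steps.

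Let $c(Y)$ be the total number of cycles. Since $c(Y)\le41|T|/42$, we have
$${\rm eu}(Y):=|D|-2|T|+c(Y)\le L(Y)-|T|/42.\tag{3}$$

If we attach a disc to every cell and every cycle in the graph of a smooth action, we obtain the corresponding covering surface. Thus $Y$ defines a subcomplex of an orientable hyperbolic surface, with Euler characteristic ${\rm eu}(Y)$.

When $Y$ is connected, the words read along closed walks at a base point form a subgroup of $\Delta$, which we call the *group of* $Y$. It is a quotient of $\pi_1(Y)$. A regular neighbourhood of $Y$ either has non-empty boundary or is a closed surface of genus at least $2$. Hence ${\rm eu}(Y)\le0$ if the group of $Y$ is non-trivial, and ${\rm eu}(Y)\le-1$ if it is not cyclic.

An *embedding* of $Y$ in an element of $\mathcal X_n$ is an injection $D\to[n]$ taking cells to cells. Let $\mathcal N(Y)$ be the expected number of embeddings.

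LEMMA 3.1. *As $n\to\infty$ we have $Z\to1$, and for each fixed patch $Y$:*

a) $\mathcal N(Y)=O(n^{{\rm eu}(Y)+3L(Y)})$;

b) $\mathcal N(Y)=O(n^{{\rm eu}(Y)})$ *if $Y$ is saturated;*

c) $\mathcal N(Y)\sim n^{{\rm eu}(Y)}$ *if $Y$ is convex.*

*Proof.* Regard $D$ as a subset of $[n]$, and let $\mathcal A$ be the event that $x_1,x_2,x_3$ contain all the steps of $Y$. By Lemma 2.2, $\mathbf P_0(\mathcal A)\sim n^{c(Y)-3|T|}$.

Let $V_i$ be $[n]$ with the $i$-th entries of the cells of $T$ removed. It has size $N=n-|T|$. Given $\mathcal A$, the $x_i$ are independent and give bijections $V_i\to V_{i+1}$. Also $\sigma$ is an even permutation of $V_1$ and fixes all other points. Put
$$Z_Y=\tfrac12\sum_{\tau\vdash N}d_\tau\,\mathbf E_0\big[\chi_\tau(\sigma|_{V_1})\mid\mathcal A\big].$$
By (1), $Z_\emptyset=Z$ and
$$\mathcal N(Y)=(n)_{|D|}\,\mathbf P_0(\mathcal A)\,\frac{n!}{N!}\,\frac{Z_Y}Z=(1+o(1))\,n^{{\rm eu}(Y)}\,\frac{Z_Y}Z.$$
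It is enough to show that $Z_Y$ is $O(n^{3L(Y)})$, $O(1)$ and $1+o(1)$ in the three respective cases. The empty patch is convex, so this will also give $Z\to1$.

Identify the sets $V_i$ by bijections fixing every point outside $D$. If we condition further on the complete cycles through $D$, then Lemma 2.1 applies with $s=7|D|$. So the partitions of depth at least some $R=R(Y)$ contribute $o(1)$. The two partitions of depth $0$ contribute $1$. It remains to estimate the term belonging to a partition $\tau$ with first row $N-k$, where $k\ge1$ is fixed.

Let $M_i$ be the Hilbert space of functions on injective $k$-tuples in $V_i$, and let $Q_i$ be the orthogonal projection onto its $\tau$-isotypic component. By Young's rule, $\tau$ occurs for $k$-tuples but not for $(k-1)$-tuples. Thus $d_\tau\le n^k$, and

$(*)$ *a function in the image of $Q_i$ has sum zero over any one coordinate, the other coordinates being fixed.*

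The bijection $x_i$ induces a unitary map $M_i\to M_{i+1}$ which intertwines $Q_i$ and $Q_{i+1}$. Its conditional mean $H_i$ has matrix entries
$$H_i(I,J)=\mathbf P_0(Ix_i=J\mid\mathcal A).$$
By independence, the trace of $\prod_iQ_iH_iQ_{i+1}$ is a positive integer multiple of $\mathbf E_0[\chi_\tau\mid\mathcal A]$. Put
$$(\beta_1,\beta_2,\beta_3)=(0,\tfrac13,\tfrac23).$$
Hölder's inequality for Schatten norms, with the operator norm for $i=1$, gives
$$\big|\mathbf E_0[\chi_\tau\mid\mathcal A]\big|\le\prod_{i=1}^3\|Q_iH_iQ_{i+1}\|_{1/\beta_i}.\tag{4}$$

Fix $i$. The *pattern* of a pair $(I,J)$ is the set of equalities holding among the coordinates $I_a$, the coordinates $J_b$ and the points of $D$. For large $n$, the patterns form a finite poset under inclusion which does not depend on $n$. Let $s(\pi)$ be the number of coordinates $I_a$ which the pattern $\pi$ equates to points of $D$.

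The entry $H_i(I,J)$ depends only on the pattern $\pi$, and we denote it by $a_\pi$. The $k$ steps $I_a\to J_a$ are all new, meaning that they do not belong to $Y$. By Lemma 2.2, either $a_\pi=0$, or
$$a_\pi=O(n^{-k+z(\pi)}),$$
where these steps complete $z(\pi)$ new cycles, all of length $m_i$.

Let $B_\pi(I,J)$ be $1$ if $(I,J)$ satisfies all the equalities in $\pi$, and possibly others, and let it be $0$ otherwise. Möbius inversion gives $H_i=\sum c_\pi B_\pi$. Here $c_\pi$ is a linear combination, with coefficients independent of $n$, of the $a_{\pi'}$ with $\pi'\subseteq\pi$.

If some coordinate of $I$ or $J$ occurs in no equality of $\pi$, then $Q_iB_\pi Q_{i+1}=0$ by $(*)$. For every other $\pi$, each of $I$ and $J$ determines the other. In that case $B_\pi$ is a partial permutation matrix with at most $n^{k-s(\pi)}$ non-zero entries, and
$$\|B_\pi\|_{1/\beta_i}\le n^{\beta_i(k-s(\pi))}.$$
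Since $s(\pi')\le s(\pi)$ whenever $\pi'\subseteq\pi$, we obtain
$$\|Q_iH_iQ_{i+1}\|_{1/\beta_i}=O(n^{-k+\beta_ik+\theta_i}),\qquad\theta_i=\max_{a_\pi\ne0}\big(z(\pi)-\beta_is(\pi)\big).$$
As $\sum\beta_i=1$, it follows from (4) that
$$d_\tau\,\mathbf E_0[\chi_\tau\mid\mathcal A]=O(n^{\theta_1+\theta_2+\theta_3-k}).\tag{5}$$

A new cycle either consists of $m_i$ new steps or contains one of the $L(Y)$ old paths. Hence $\theta_i\le k/m_i+L(Y)$, which proves (a).

Now suppose that $Y$ is saturated. Put $(w_1,w_2,w_3)=(\frac12,\frac13,\frac16)$, but replace $w_3$ by $\frac17$ if $Y$ is convex. Consider a new cycle containing $j$ new steps, and $b$ old paths which have at least one step. We claim that
$$w_ij+\beta_ib\ge1.$$
If $b=0$ then $j=m_i$, and the claim holds. If $b>0$ then $i\ne1$, and the following cases remain.

- If $i=2$, then $b=1$ and $j=2$, giving $\frac23+\frac13=1$.
- If $i=3$ and $b\ge2$, then $\beta_3b>1$.
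- If $i=3$ and $b=1$, then $j\ge2$, giving at least $\frac26+\frac23=1$. In the convex case $j\ge3$, giving at least $\frac37+\frac23>1$.

Each of these $b$ paths ends at a different coordinate $I_a\in D$. Summing the claim over the new cycles therefore gives $\theta_i\le w_ik$. Thus (5) is $O(1)$ for a saturated patch, and $O(n^{-k/42})$ for a convex one. This proves (b) and (c). ∎

LEMMA 3.2. *If $Y$ is a connected patch whose group is not cyclic, then $\mathcal N(Y)=O(1/n)$.*

*Proof.* If $Y$ is saturated, apply Lemma 3.1(b). Otherwise some path of type $i$ has $m_i-1$ steps, and in any embedding $x_i$ takes its last point to its first. Adjoin the cell containing this step. This adds one cell and at most one point, so $L$ does not increase. Hence $\mathcal N(Y)\le\sum\mathcal N(Y')$ for finitely many connected patches $Y'$, each with non-cyclic group, one more cell than $Y$, and $L(Y')\le L(Y)$.

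Repeat this process, stopping when the patch is saturated or has at least $42(4L(Y)+1)$ cells. In the second case (3) and Lemma 3.1(a) give the bound $O(1/n)$. ∎

LEMMA 3.3. *Let $\gamma_0\in\Delta$ be hyperbolic. In the right regular action of $\Delta$ there is an infinite connected convex patch $\widetilde Y$, containing $1$, which is invariant under left multiplication by $\gamma_0$ and finite modulo $\langle\gamma_0\rangle$.*

*Proof.* Tessellate $\mathcal H$ by equilateral triangles, seven at each vertex. The group $\Delta$ acts simply transitively on the directed edges, so we identify $\delta\in\Delta$ with $\delta e_0$ for a suitable directed edge $e_0$. Right multiplication by $x_1$ reverses an edge, by $x_2$ moves it around the face on its left, and by $x_3$ turns it about its initial vertex.

To a set $\mathcal E$ of undirected edges, associate the patch formed by the cells whose first entry is an orientation of an edge in $\mathcal E$. Its steps of type $1$ all lie in cycles. Its non-trivial paths of types $2$ and $3$ correspond to runs of consecutive edges of $\mathcal E$ around faces and vertices. So the patch is convex provided that:

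(i) if $\mathcal E$ contains two sides of a face, it contains the third;

(ii) if $\mathcal E$ contains five consecutive edges at a vertex, it contains all seven.

Call two edges adjacent if they are sides of a common face. If $\mathcal E$ is connected in this sense, then so is the patch.

Choose a connected $\gamma_0$-invariant set $\mathcal E_0$ which contains $e_0$ and is finite modulo $\langle\gamma_0\rangle$. Let $\mathcal E$ be its closure under rules (i) and (ii). Then $\mathcal E$ is connected and invariant, and we need only show that it lies within a bounded distance of the axis of $\gamma_0$. We use a separation argument in the manner of Scott [**22**].

A *midline* is a geodesic through the midpoints of two sides of a face. By half-turn symmetry, it crosses every face that it meets in this way. The midlines form a locally finite $\Delta$-invariant family, and they cut $\mathcal H$ into bounded regions. For a half-plane $\Pi$ bounded by a midline, let $\mathcal E_\Pi$ be the set of sides of the faces meeting $\Pi$.

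At a vertex in $\Pi$, all seven edges lie in $\mathcal E_\Pi$. At a vertex outside $\Pi$, the midline crosses either no edge or exactly two consecutive edges, since the union of the faces at that vertex is convex. So either no face at this vertex meets $\Pi$, or exactly three consecutive faces do. In the latter case exactly four consecutive edges lie in $\mathcal E_\Pi$. Thus $\mathcal E_\Pi$ satisfies (i) and (ii).

Suppose that there are edges $e_j\in\mathcal E$ whose distance from the axis tends to infinity. Choose $\delta_j\in\Delta$ taking $e_j$ to $e_0$. Along a subsequence, the sets $\delta_j\mathcal E_0$ shrink to a point $\xi\in\partial\mathcal H$. A ray to $\xi$ from a generic point near $e_0$ crosses infinitely many midlines transversally. One of these bounds a half-plane $\Pi$ such that $e_0\notin\mathcal E_\Pi$ and $\xi$ is interior to the ideal boundary of $\Pi$. For large $j$ we have $\delta_j\mathcal E_0\subseteq\mathcal E_\Pi$, and hence $e_0\in\delta_j\mathcal E\subseteq\mathcal E_\Pi$. This is a contradiction. ∎

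Each hyperbolic $\gamma\in\Delta$ can be written uniquely as $\gamma_0^r$, where $r=r(\gamma)\ge1$ and $\gamma_0$ generates the centralizer of $\gamma$. Let ${\rm fix}(\gamma)$ be the number of its fixed points in $[n]$.

THEOREM 3.1. *For every hyperbolic $\gamma\in\Delta$ we have $\limsup_{n\to\infty}\mathbf E\,{\rm fix}(\gamma)\le r(\gamma)$.*

*Proof.* A fixed point $p$ of $\gamma$ lies in a $\gamma_0$-cycle of some length $d$ dividing $r$. The map $\delta\mapsto p\delta$ sends $Y_d=\langle\gamma_0^d\rangle\backslash\widetilde Y$ onto a connected patch in $[n]$. Since $\langle\gamma_0^d\rangle$ is torsion-free, it acts freely on the cosets of each $\langle x_i\rangle$, so $Y_d$ is convex. Its group is non-trivial, so Lemma 3.1(c) gives $\mathcal N(Y_d)\le1+o(1)$. This bounds the expected number of points $p$ for which the map is injective.

Otherwise $p\delta=p\delta'$ for two points of $\widetilde Y$ with $\delta'\delta^{-1}\notin\langle\gamma_0^d\rangle$. As the cycle of $p$ has length exactly $d$, we even have $\delta'\delta^{-1}\notin\langle\gamma_0\rangle$. The group of the image patch then contains the non-commuting elements $\gamma_0^d$ and $\delta'\delta^{-1}$. There are finitely many possible images, so by Lemma 3.2 these points contribute $O(1/n)$. Summing over the divisors $d$ of $r$ completes the proof. ∎

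## 4. *Small eigenvalues*

We first show that the expected number of fixed points is very nearly a rational function of $n$.

LEMMA 4.1. *Let $w$ be a non-empty positive word of length at most $s$ in the $x_i$, let $R\ge1$ be an integer, and put $v=s+3R$. There is a polynomial $\Phi$ such that, whenever $n$ exceeds an absolute constant and $n\ge\max(v,R^4)$,*
$$\left|Z\,\mathbf E\,{\rm fix}(w)-\frac{\Phi(n)}{(n)_v^3}\right|\le n^{21s+4-R/200}.$$
*Moreover $Z=1+O(1/n)$.*

*Proof.* By (1),
$$Z\,\mathbf E\,{\rm fix}(w)=\tfrac12\sum_\tau d_\tau\,\mathbf E_0[{\rm fix}(w)\chi_\tau(\sigma)].$$
The event that $w$ fixes a given point is a disjoint union of events, each of which prescribes at most $s$ complete cycles of each $x_i$. By Lemma 2.1, the partitions of depth at least $R$ therefore contribute at most $n\cdot n^{21s+3-R/200}$.

Now let $\tau=(n-k,\tau')$ with $k<R$. Then $d_\tau$ is a polynomial in $n$. Also $\chi_\tau(\sigma)$ is a linear combination, with coefficients independent of $n$, of products $\prod_l{\rm fix}(\sigma^{j_l})$ with $\sum j_l\le k$; see [**17**, I.7] for these character polynomials.

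We are left with expectations of products of the numbers of fixed points of words of total length at most $v$. Such a product counts tuples of closed walks. Classify these by the coincidences among their points. A class with $u\le v$ distinct points contributes $(n)_u$ times three probabilities of the kind in Lemma 2.2. This is a polynomial divided by $(n)_v^3$.

Finally, take $w=x_1^2$ and a large fixed $R$. We find that $Z$ differs by $O(1/n)$ from a rational function of $n$. Since $Z\to1$, we have $Z=1+O(1/n)$. ∎

Let $G=\phi*\phi$, where $\phi$ is a smooth, even, non-negative function supported in $(-\frac12,\frac12)$. Put $h(r)=\int G(u)e^{iru}du$, and normalize $\phi$ so that $h(i/2)=1$. Let $\rho=h(0)<1$. We have $0\le h(r)\le\rho$ for real $r$, and there is a constant $c_0>0$ such that
$$\rho+2c_0y^2\le h(iy)\le1\qquad(0\le y\le\tfrac12).\tag{6}$$
Let $0=\lambda_0\le\lambda_1\le\cdots$ be the eigenvalues of $X$. Write $\lambda_l=\frac14+r_l^2$ and $h_l=h(r_l)\in[0,1]$, so that $h_0=1$. Below, $C$ denotes various constants which depend only on $G$ unless we say otherwise.

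For $j\ge1$, the Selberg trace formula [**9**] for the permutation representation on $[n]$ reads
$$\sum_lh_l^j=\frac n{84}\int_{\mathbf R}h(r)^j\,r\tanh(\pi r)\,dr+\sum_{[\gamma]}{\rm fix}(\gamma)\,\omega_j(\gamma),\tag{7}$$
where
$$\omega_j(\gamma)=\frac{\ell(\gamma_0)\,G^{*j}(\ell(\gamma))}{2\sinh(\ell(\gamma)/2)}\ge0.$$
Here $[\gamma]$ runs over the hyperbolic conjugacy classes of $\Delta$, and $\ell$ denotes translation length. There are no elliptic terms because the action is smooth. Note that $G^{*j}$ is supported in $(-j,j)$, and that $G^{*j}\le\frac1{2\pi}\int h^j\le C\rho^j$.

In the trace formula for $\Delta\backslash\mathcal H$ itself, the identity and elliptic terms are non-negative. So (D) gives
$$\sum_{[\gamma]}\omega_j(\gamma)\le1+C\rho^j.$$
There are $O(e^x)$ classes of length at most $x$, so the proper powers satisfy
$$\sum_{r(\gamma)\ge2}r(\gamma)\,\omega_j(\gamma)\le C\rho^j\sum_{\ell(\gamma_0)\le j}\ell(\gamma_0)e^{-\ell(\gamma_0)}\le Cj^2\rho^j.$$

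For a continuous function $f$ on $[0,1]$, with supremum norm $\|f\|$, define
$$W_n(f)=\mathbf E\sum_lh_lf(h_l)-\frac n{84}\int_{\mathbf R}h(r)f(h(r))\,r\tanh(\pi r)\,dr.$$
By (7) with $j=1$, we have $|W_n(f)|\le Cn\|f\|$. Theorem 3.1 and the two estimates above give
$$\limsup_{n\to\infty}W_n(t^{j-1})\le1+Cj^2\rho^j.\tag{8}$$

LEMMA 4.2. *For every smooth $f$ on $[0,1]$ the limit $W(f)=\lim W_n(f)$ exists, and*
$$|W(f)|\le C\|f\|_{C^8},\qquad|W_n(f)-W(f)|\le C\|f\|_{C^{14}}/n.$$

*Proof.* First let $f=\sum_{j=1}^qb_jt^{j-1}$ be a polynomial with $\|f\|\le1$, so that $\sum|b_j|\le C^q$. By (7), $W_n(f)$ is a linear combination of the numbers $\mathbf E\,{\rm fix}(\gamma)$ with $\ell(\gamma)<q$. Its coefficients are independent of $n$, and their absolute values have sum at most $C^q$. In particular, $W_n(f)$ is bounded as $n\to\infty$, by Theorem 3.1.

Since $\Delta$ is cocompact, all these classes are represented by positive words of length at most some integer $s\le Cq$. Apply Lemma 4.1 with $R=200(21s+q+7)$, so that $v\le Cq$. Let $n_1=C_1q^4$, where $C_1$ is a sufficiently large fixed multiple of $84$. For $n\ge n_1$ we get
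$$Z\,W_n(f)=n\,\frac{P(1/n)}{B(1/n)}+O(n^{-3}),\qquad B(t)=\prod_{j<v}(1-jt)^3,\tag{9}$$
uniformly in $f$ and $q$. Here $P$ is a Laurent polynomial with no exponent greater than $d=3v+1$. Because $W_n(f)$ is bounded, $P$ is in fact a polynomial, and $P(0)=0$.

On the interval $I=[0,1/n_1]$ we have $\frac12\le B\le1$. Since $|W_n(f)|\le Cn$, we have $|P(1/n)|\le C$ for all multiples $n\ge n_1$ of $84$. Every point of $I$ lies within $84/n_1^2$ of one of these points $1/n$. Markov's inequality $\|P'\|_I\le2d^2n_1\|P\|_I$ now gives
$$\|P\|_I\le C+168\,d^2n_1^{-1}\|P\|_I.$$
Our choice of $C_1$ therefore ensures that $\|P\|_I\le2C$.

Applying Markov's inequality to $P$, $B$ and their derivatives, we see that $F=P/B$ satisfies $\|F'\|_I\le Cq^6$ and $\|F''\|_I\le Cq^{12}$. By (9), Taylor's theorem and $Z=1+O(1/n)$, we obtain $W(f)=F'(0)$ and
$$|W(f)|\le Cq^6,\qquad|W_n(f)-W(f)|\le Cq^{12}/n.$$
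The second bound also holds for $n<n_1$, by the trivial bound on $W_n(f)$.

Finally, expand a smooth $f$ in the Chebyshev polynomials of $[0,1]$. The $q$-th coefficient is $O(\|f\|_{C^m}q^{-m})$ for each fixed $m$. We may sum the two bounds, using $m=8$ and $m=14$ respectively. ∎

THEOREM 4.1. *For $0<\epsilon\le1/4$ we have $\mathbf P\big(\lambda_1\le\frac14-\epsilon\big)\le C\epsilon^{-14}n^{-1}$.*

*Proof.* Put $\rho_2=\rho+c_0\epsilon$. Choose a smooth $\psi:[0,1]\to[0,1]$ which is $0$ on $[0,\rho_2]$ and $1$ on $[\rho+2c_0\epsilon,1]$, with $\|\psi\|_{C^{14}}\le C\epsilon^{-14}$. By (6),
$$\rho\,\mathbf P\big(\lambda_1\le\tfrac14-\epsilon\big)\le\mathbf E\sum_{l\ge1}h_l\psi(h_l)=W_n(\psi)-1.$$
By Lemma 4.2, it is enough to show that $W(\psi)\le1$.

Choose $\rho_1\in(\rho,\rho_2)$, and a smooth $\eta:[0,1]\to[0,1]$ which is $0$ on $[0,\rho]$ and $1$ on $[\rho_1,1]$. Then
$$W_n(t^{j-1}\eta)=\mathbf E\sum_lh_l^j\eta(h_l)\ge1+\rho_2^{j-1}\big(W_n(\psi)-1\big).$$
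On the other hand, $\|t^{j-1}(1-\eta)\|_{C^8}=O(j^8\rho_1^j)$, with a constant depending on $\eta$. So (8) and Lemma 4.2 give $W(t^{j-1}\eta)\le1+O(j^8\rho_1^j)$. Hence
$$W(\psi)-1\le O\big(j^8(\rho_1/\rho_2)^j\big),$$
and we let $j\to\infty$. ∎

## 5. *The main results*

From now on $n=84(g-1)$ and $a_n=|\mathcal X_n|/n!$. There are $n!/(m^{n/m}(n/m)!)$ permutations of $[n]$ with all cycles of length $m$. So the definition of $Z$, Lemma 4.1 and Stirling's formula give
$$a_n=\frac{2Z\,n!}{\prod_i m_i^{n/m_i}(n/m_i)!}=\big(1+O(1/n)\big)\frac{\sqrt{42}}{\pi n}\Big(\frac ne\Big)^{n/42}.\tag{10}$$
In particular $a_n=(n!)^{1/42}e^{o(n)}$. To compare this with the contributions of other groups, we need a bound which is uniform in the signature.

LEMMA 5.1. *A cocompact Fuchsian group $\Gamma$ has at most $Np(N)(N!)^{\kappa(\Gamma)}$ torsion-free subgroups of index $N$.*

*Proof.* Let $\Gamma$ have signature $(h;m_1,\dots,m_r)$. In the action on the cosets of such a subgroup, the $j$-th elliptic generator lies in the class $\mathcal C_j$ of permutations with all cycles of length $m_j$. By Frobenius's formula (see [**14**]), the number of homomorphisms $\Gamma\to S_N$ with this property is
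$$(N!)^{2h-1}\sum_\tau d_\tau^{\,2-2h-r}\prod_j|\mathcal C_j|\,\chi_\tau(\mathcal C_j).$$
By (2), $|\mathcal C_j|\,|\chi_\tau(\mathcal C_j)|\le(N!)^{1-1/m_j}d_\tau^{1/m_j}$. The number is therefore at most
$$(N!)^{1+\kappa(\Gamma)}\sum_\tau d_\tau^{-\kappa(\Gamma)}\le(N!)^{1+\kappa(\Gamma)}p(N).$$
Each subgroup accounts for $(N-1)!$ of these homomorphisms. ∎

For each prime $\mathfrak p$ of $\mathbf Q(\cos2\pi/7)$, reduction modulo $\mathfrak p$ gives an action of $\Delta$ on the projective line over the residue field. It is transitive by strong approximation. We call a surface subgroup of $\Delta$ *ordinary* if it is a maximal subgroup of $\Delta$, but is not a point stabilizer in any of these actions. The argument for part (a) below follows Girondo, Torres-Teigell and Wolfart [**8**].

LEMMA 5.2. *There is a constant $c>0$ for which the following hold.*

a) *If $K$ is ordinary and $uKu^{-1}\le\Delta$ with $u\in PSL(2,\mathbf R)$, then $u\in\Delta$. Moreover $N(K)=K$.*

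b) *The number of surface subgroups of index $n$ in $\Delta$ which are not ordinary is $O(e^{-cn}a_n)$.*

c) *The number of arithmetic surfaces of genus $g$ which are not uniformized by a subgroup of $\Delta$ is $O(e^{-cn}a_n)$.*

*Proof.* (a) The element $u$ commensurates $\Delta$, so by (C) it comes from the quaternion algebra. Suppose that $u\notin\Delta=N(\Delta)$. Then the maximal orders $\mathcal O$ and $u^{-1}\mathcal Ou$ differ at some prime $\mathfrak p$, so $K$ fixes two distinct vertices of the Bruhat–Tits tree at $\mathfrak p$. It therefore fixes an edge at the vertex $\mathcal O$, that is, a point of the projective line. Being maximal in $\Delta$, it is the stabilizer of this point, contrary to hypothesis.

Thus $N(K)$ lies in $\Delta$, and equals $K$ or $\Delta$. A normal subgroup which is a maximal subgroup has prime index, whereas $84$ divides the index of $K$. So $N(K)=K$.

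(b) At most three primes have norm $n-1$, so there are at most $3n$ point stabilizers of index $n$. Any other subgroup $K$ to be counted satisfies $K<\Gamma<\Delta$ for some $\Gamma$, with $|\Delta:\Gamma|=j\ge2$ and $|\Gamma:K|=N\ge2$.

We have $(N!)^j(j!)^N\le(jN)!$, since $ab\le(a-1)j+b$ for $a\ge1$ and $1\le b\le j$. By (B) and Lemma 5.1, the number of these $K$ with given $j$ is at most
$$C(j!)^{1/41}Np(N)(N!)^{j/42}\le e^{o(n)}(n!)^{1/42}(j!)^{1/41-N/42}.$$
The last factor is at most $(j!)^{-N/100}\le2^{-n/200}$. Now sum over $j$.

(c) The surface group lies in a maximal arithmetic group $\Gamma$ which is not conjugate to $\Delta$ and has coarea at most $4\pi(g-1)$. By (A), there are $e^{o(g)}$ choices for $\Gamma$ up to conjugacy. The index is
$$N=(2g-2)/\kappa(\Gamma)\le N_0:=48(g-1).$$
Since $(N!)^{1/N}$ increases with $N$, we have
$$(N!)^{\kappa(\Gamma)}=(N!)^{(2g-2)/N}\le(N_0!)^{1/24}=(4/7)^{2g}e^{o(g)}a_n.$$
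The result now follows from Lemma 5.1. ∎

THEOREM 5.1. *There are absolute constants $c,C>0$ such that the following hold for all sufficiently large $g$.*

a) *The number of compact arithmetic Riemann surfaces of genus $g$ is*
$$A(g)=\frac{1+O(1/g)}{2\pi\sqrt{42}\,(g-1)}\left(\frac{84(g-1)}e\right)^{2g-2}.$$

b) *All but a proportion $Ce^{-cg}$ of them are uniformized by subgroups of the $(2,3,7)$ triangle group and have trivial automorphism group.*

c) *For $0<\epsilon\le1/4$, all but a proportion $C\epsilon^{-14}g^{-1}$ of them satisfy $\lambda_1>\frac14-\epsilon$.*

*Proof.* An action in $\mathcal X_n$ is intransitive if and only if $\lambda_1=0$. By Theorem 4.1 this has probability $O(1/n)$. Each surface subgroup of index $n$ corresponds to $(n-1)!$ transitive actions, so $\Delta$ has $(1+O(1/n))\,na_n$ such subgroups. By Lemma 5.2(b), the same estimate holds for the ordinary ones.

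By Lemma 5.2(a), the ordinary subgroups of index $n$ fall into conjugacy classes of size $n$ in $\Delta$. Distinct classes give non-isomorphic surfaces, and these surfaces have trivial automorphism groups. By Lemma 5.2(b) and (c), there are only $O(e^{-cn}a_n)$ other arithmetic surfaces of genus $g$. Together with (10), this proves (a) and (b).

Each surface uniformized by an ordinary subgroup arises from exactly $n!$ elements of $\mathcal X_n$. So at most $a_n\mathbf P(\lambda_1\le\frac14-\epsilon)$ of these surfaces have $\lambda_1\le\frac14-\epsilon$, and (c) follows from Theorem 4.1. ∎

Taking $\epsilon=g^{-1/15}$ gives the bound stated in the Introduction. With Huber's upper bound [**12**], it shows that $\lambda_1$ tends to $1/4$ in probability for a uniformly chosen arithmetic surface of genus $g$.

*Remark* 5.1. Surfaces with symmetry are rarer than part (b) indicates. For fixed $k\ge2$, the number of arithmetic surfaces of genus $g$ with at least $k$ automorphisms is at most $g^{(2/k+o(1))g}$, with equality when $k$ divides $g-1$.

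For the upper bound, $N(K)$ is arithmetic of coarea at most $4\pi(g-1)/k$, so (A) leaves $g^{(2/k+o(1))g}$ choices for it. If $K$ has index $m\le84(g-1)$ in $N(K)$, then $N(K)$ has $d\le4g/m+4$ generators. By Lubotzky [**16**], it has at most $m^{O(d\log m)}=e^{O(g)}$ normal subgroups of index $m$.

For the lower bound, take an unramified cyclic cover of degree $k$ of each arithmetic surface of genus $1+(g-1)/k$. By Hurwitz's bound, each surface of genus $g$ arises at most $84(g-1)$ times.

*Remark* 5.2. By Lemma 5.1, a fixed closed surface has at most $e^{o(g)}((g-1)/e)^{2g-2}$ covers of genus $g$. This is an exponentially small proportion of $A(g)$, so Theorem 5.1(c) cannot be read off from [**10**] or [**20**]. Our theorem allows exceptional surfaces and an error $\epsilon$, so it makes no assertion about Selberg's conjecture for congruence groups.
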